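\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}

\title{Ibragimov's problem for upper and lower $\psi$-mixing sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The central limit theorem holds for stationary $\varphi$-mixing sequences under an additional assumption on the moments or on the rate of mixing. Ibragimov and Iosifescu conjectured that this theorem and the invariance principle need only a finite second moment and divergence of the variance of the sums. We prove both conjectures for all $\psi^*$-mixing sequences and for all $\psi'$-mixing sequences. In these classes the joint law of the past and the distant future is compared with the product of its marginals from one side only. The main step shows that a one-sided bound forces the dependence between blocks of comparable length and distance to be summable over dyadic scales, whatever the rate of mixing. Continuity of the spectral density and a second-order coding theorem for $\psi^*$-mixing sources also follow.
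\end{abstract}

\section{Introduction}

Sums of weakly dependent random variables are asymptotically normal under broad conditions. Let $X=(X_k)$ be a strictly stationary sequence with $\E X_0=0$ and $\E X_0^2<\infty$. Put $S_n=X_1+\dots+X_n$ and $\sigma_n^2=\E S_n^2$. Ibragimov \cite{Ibr62} proved the central limit theorem for $S_n/\sigma_n$ when $X$ is $\varphi$-mixing, $\sigma_n\to\infty$, and some moment of order greater than two is finite. He conjectured that the last condition can be dropped \cite[p.~393]{IbL71}, and Iosifescu \cite{Ios77} conjectured the same for the weak invariance principle. Both conjectures are listed as unsolved in Bradley's survey \cite[Section~2.3]{Bra05}.

In the standard hierarchy \cite[Section~2.1]{Bra05}, three conditions lie between $m$-dependence and $\varphi$-mixing. They concern the ratio $P(\Gamma_1\cap\Gamma_2)/(P(\Gamma_1)P(\Gamma_2))$ for a past event $\Gamma_1$ and a distant future event $\Gamma_2$. The $\psi$-mixing condition requires this ratio to be uniformly close to $1$. The $\psi^*$-mixing condition keeps only the upper bound, and the $\psi'$-mixing condition keeps only the lower bound. Both are strictly weaker than $\psi$-mixing, and neither implies the other. We study Ibragimov's problem for these two classes. Nothing is claimed for general $\varphi$-mixing sequences.

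Earlier theorems with two moments use an extra hypothesis. Ibragimov \cite{Ibr75} assumed that the maximal correlation coefficients satisfy $\sum_j\rho(2^j)<\infty$. Under $\rho$-mixing alone this rate is essentially sharp \cite{Bra87}; see \cite{Mat26} for recent work on the trade-off between rates and moments. Peligrad proved both conjectures when $\liminf\sigma_n^2/n>0$ \cite{Pel85}, and she treated regularly varying tails in \cite{Pel90}. Bradley \cite{Bra97} proved that $\psi'$-mixing Markov chains are interlaced $\rho$-mixing, a property that implies the conclusion of both conjectures. For such chains the rate of mixing is exponential, whereas in general even $\psi$-mixing can be arbitrarily slow \cite{KeO76}. We know of no published proof of the conjectures even for $\psi$-mixing sequences.

Our method resembles the scheme by which V'yugin \cite{Vyu03} proved non-robustness of universal codes. He builds an exceptional trajectory scale by scale. Each stage is repeated until it is well distributed in the next one, the trajectory is sent again and again into a thin part of the space, and each excursion is paid for in randomness deficiency, which is a logarithmic likelihood ratio. Any unbounded allowance pays for infinitely many excursions. Our argument runs in the opposite direction. Our likelihood ratio compares the process with its copy cut into independent past and future. A one-sided mixing condition bounds the allowance, so the total dependence that can be collected over all scales is finite. The weights that perform the excursions are related to the Riesz products in Sidon's theorem on lacunary series \cite[Chapter~VI]{Zyg59} and to multiplicative cascades \cite{KaP76}.

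We prove that for every centered, square integrable, strictly stationary sequence which is $\psi^*$-mixing or $\psi'$-mixing, either $\sigma_n$ is bounded, or $\sigma_n^2/n$ has a positive finite limit and the weak invariance principle holds (Theorem~\ref{clt}).

\section{Mixing conditions and measures of dependence}\label{prelim}

Basic facts on mixing can be found in \cite{Bra05}. Let $X=(X_k)_{k\in\mathbb Z}$ be a strictly stationary sequence with values in a measurable space, and let $X'$ be an independent copy of $X$. We write $X_A=(X_k)_{k\in A}$, $\F_n=\sigma(X_k:k\le n)$ and $\F^n=\sigma(X_k:k\ge n)$. Intervals of indices consist of integers, and logarithms are natural. The letter $c$ denotes absolute constants, which may differ from line to line.

Let $m\ge1$ and $\delta>0$. Consider the \emph{upper} and the \emph{lower} condition
\begin{align}
P(\Gamma_1\cap\Gamma_2)&\le e^{\delta}P(\Gamma_1)P(\Gamma_2)
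&&\text{for all }\Gamma_1\in\F_0,\ \Gamma_2\in\F^m,\label{upper}\\
P(\Gamma_1\cap\Gamma_2)&\ge e^{-\delta}P(\Gamma_1)P(\Gamma_2)
&&\text{for all }\Gamma_1\in\F_0,\ \Gamma_2\in\F^m.\label{lower}
\end{align}
The sequence is \emph{$\psi^*$-mixing} if for every $\delta>0$ condition (\ref{upper}) holds with some $m$. It is \emph{$\psi'$-mixing} if the same is true of (\ref{lower}). We call $X$ \emph{$(m,\delta)$-decoupled} if at least one of the conditions (\ref{upper}), (\ref{lower}) holds. This property is invariant under reversal of time. If $X$ is $(m,\delta)$-decoupled and $N\ge m$, then the sequence of blocks $(X_{kN+1},\dots,X_{kN+N})$, $k\in\mathbb Z$, is $(2,\delta)$-decoupled.

For disjoint $A,B\subset\mathbb Z$, let $\mu$ be the law of $(X_A,X_B)$ and $\mu'$ the law of $(X_A,X'_B)$. Let $\nu=\mu-\mu'$ have the Jordan decomposition $\nu^+-\nu^-$. Both marginals of $\nu$ vanish, so $\nu^+$ and $\nu^-$ have the same marginals. Since $\nu^+\le\mu$, these marginals have densities $r_A$ and $r_B$ with respect to the laws of $X_A$ and $X_B$. One may think of $r_A$ as the variation distance between the law of $X_B$ given $X_A$ and the unconditional law. Our measure of dependence is
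$$
\tau(A,B)=\max\{\|r_A\|_2,\|r_B\|_2\}.
$$

Suppose that $X$ is $(m,\delta)$-decoupled and $\min B-\max A\ge m$. An inequality between finite measures extends from rectangles to the product $\sigma$-field. Hence
\begin{equation}\label{dom}
\mu\le e^\delta\mu'\ \text{ under (\ref{upper})},\qquad
\mu\ge e^{-\delta}\mu'\ \text{ under (\ref{lower})}.
\end{equation}
Taking products of measures, we see that the sequence of pairs $(X_k,X'_k)$ is $(m,2\delta)$-decoupled. Also, (\ref{dom}) gives $\nu^+\le\delta\mu$ in the first case and $\nu^-\le\delta\mu'$ in the second. In both cases
\begin{equation}\label{small}
r_A\le\delta,\qquad r_B\le\delta,\qquad\tau(A,B)\le\delta.
\end{equation}
In particular, for every $\Gamma\in\F^{k+m}$,
\begin{equation}\label{phi}
|P(\Gamma\mid\F_k)-P(\Gamma)|\le\delta\quad\text{almost surely}.
\end{equation}
A sequence is \emph{$\varphi$-mixing} if for every $\delta>0$ inequality (\ref{phi}) holds with some $m$. Thus both our classes consist of $\varphi$-mixing sequences.

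For complex random variables put $\Cov(\xi,\eta)=\E\xi\bar\eta-\E\xi\,\E\bar\eta$. The second part of the next proposition is Delyon's covariance inequality (see \cite{Vie97}).

\begin{proposition}\label{basic}
1) The number $\tau(A,B)$ is the least constant such that
$$
\Bigl|\int ug\,d\nu\Bigr|\le\tau(A,B)\|u\|_2
$$
for every real square integrable function $u$ of one of the two arguments and every measurable function $0\le g\le1$ of both arguments. In particular, $\tau(A,B)$ does not increase when $A$ and $B$ are replaced by subsets.

2) If $\xi$ and $\eta$ are square integrable functions of $X_A$ and $X_B$ respectively, then
$$
|\Cov(\xi,\eta)|\le\int|\xi||\eta|\,d|\nu|
\le2(\E|\xi|^2r_A)^{1/2}(\E|\eta|^2r_B)^{1/2}.
$$
The last expression is at most $2\tau(A,B)\|\xi\|_4\|\eta\|_4$. Under (\ref{small}) it is also at most $2\delta\|\xi\|_2\|\eta\|_2$.
\end{proposition}
{\it Proof}. Let $u\ge0$ depend on the first argument. Both integrals $\int ug\,d\nu^\pm$ lie between $0$ and $\E ur_A$. Splitting a general $u$ into its positive and negative parts, we get $|\int ug\,d\nu|\le\E|u|r_A\le\|u\|_2\|r_A\|_2$. Equality holds when $u=r_A$ and $g$ is the indicator of the positive set of a Hahn decomposition. The second argument is treated in the same way. Part 2 follows from the Cauchy--Schwarz inequality, since the marginals of $|\nu|$ have densities $2r_A$ and $2r_B$.
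$\bigtriangleup$

We use two published results. The first is due to Peligrad \cite[Corollary~2.2 and p.~1305]{Pel85}.

\begin{proposition}\label{peligrad}
Let $X$ be a real strictly stationary $\varphi$-mixing sequence with $\E X_0=0$, $\E X_0^2<\infty$ and $\liminf\sigma_n^2/n>0$. Then the processes $S_{\lfloor nt\rfloor}/\sigma_n$, $0\le t\le1$, converge in distribution to the standard Brownian motion.
\end{proposition}

The second is Bradley's zero-one law \cite{Bra83}; see \cite[Sections~2.5 and~4]{Bra05}. It is needed only for Corollary~\ref{single}.

\begin{proposition}\label{zero-one}
If a real strictly stationary sequence satisfies (\ref{lower}) for some $m$ and some $\delta<\infty$, then it is $\psi'$-mixing. If it is mixing in the sense of ergodic theory and satisfies (\ref{upper}) for some $m$ and some $\delta<\infty$, then it is $\psi^*$-mixing.
\end{proposition}

\section{Summability property of the local dependence coefficients}\label{summable}

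For integers $j\ge0$ and $s\ge1$ put
$$
\tau_{j,s}=\tau\bigl([-2^{j+s},-2^j],\,[2^j,2^{j+s}]\bigr).
$$
If $X$ is $(2,\delta)$-decoupled, each of these numbers is at most $\delta$. The following theorem says that their sum over all scales is of the same order. In Section~\ref{normal} it takes the place of an assumption on the rate of mixing.

\begin{theorem}\label{main}
Let $X$ be strictly stationary and $(2,\delta)$-decoupled, where $0<\delta\le1/16$. Then for every $s\ge1$
$$
\sum_{j=0}^\infty\tau_{j,s}\le(5s+300)\delta.
$$
\end{theorem}
{\it Proof}. Put $\epsilon=1$ if (\ref{upper}) holds, and $\epsilon=-1$ otherwise. Fix $J\ge2$ and let $\Sigma(s)=\sum_{j=0}^J\tau_{j,s}$. We will show that for all $s\ge1$
\begin{equation}\label{recursion}
\Sigma(s)\le(4s+266)\delta+\frac1{16}\Sigma(s+3).
\end{equation}
Since $\Sigma(s)\le(J+1)\delta$ for all $s$, iteration of (\ref{recursion}) gives
$$
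\Sigma(s)\le\sum_{i\ge0}16^{-i}(4s+12i+266)\delta\le(5s+300)\delta,
$$
and the theorem follows as $J\to\infty$.

The plan is as follows. At each scale we choose a weight that detects dependence between a left block and a right block. Between these blocks we place many translates of the weight built at the previous scales. Their average is almost constant, so the effects of different scales almost add up. Every term of the resulting weight tests dependence across a single cut, so the total effect is at most $\delta$. The error at each scale is a small multiple of another coefficient $\tau$, and this produces the last term of (\ref{recursion}).

For $2\le j\le J$ define the left, middle and right blocks
$$
A_j=[-2^{j+s},-2^j],\qquad C_j=[-2^{j-1},2^{j-1}],\qquad B_j=[2^j,2^{j+s}],
$$
and put $\tau'_j=\tau_{j-2,s+3}$. The shift by $3\cdot2^{j-2}$ takes $A_j$ into $[-2^{j+s+1},-2^{j-2}]$ and $C_j\cup B_j$ into $[2^{j-2},2^{j+s+1}]$. The opposite shift does the same for $C_j$ and $B_j$. By stationarity and monotonicity,
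\begin{equation}\label{three}
\tau(A_j,C_j)\le\tau(A_j,C_j\cup B_j)\le\tau'_j,\qquad\tau(C_j,B_j)\le\tau'_j.
\end{equation}

{\it Weights at one scale}. Consider the measures $\mu,\mu',\nu$ of the pair $(A_j,B_j)$. Let $r$ be one of the two densities $r_{A_j},r_{B_j}$ with $\|r\|_2=\tau_{j,s}$. Put $u=r/\|r\|_2$, or $u=0$ if $\|r\|_2=0$. Then $u=\sum_{k\ge1}u_k$, where
$$
u_1=u\mathbf 1\{u\le2\},\qquad u_k=u\mathbf 1\{2^{k-1}<u\le2^k\}\quad(k\ge2).
$$
Since $\E u^2\le1$, we have $\E u_k\le2^{1-k}$. The functions
$$
v_k=2^{k-1}u_k+1-2^{k-1}\E u_k
$$
satisfy $0\le v_k\le4^k$, $\E v_k=1$ and $u\le\sum_k2^{1-k}v_k$. With $d_{j,k}=\E v_kr$ we obtain
\begin{equation}\label{layers}
\tau_{j,s}=\E ur\le\sum_{k\ge1}2^{1-k}d_{j,k}.
\end{equation}

Fix $k$ and put $M=2\cdot4^k$. Let $H$ be the positive set of a Hahn decomposition of $\epsilon\nu$, and let $w_j=v_k(1+\mathbf 1_H)$. Then $0\le w_j\le M$. Since $\int v_k\,d\nu=0$, we have
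\begin{equation}\label{gain}
1\le\int w_j\,d\mu\le2,\qquad1\le\int w_j\,d\mu'\le2,\qquad
\epsilon\int w_j\,d\nu=d_{j,k}.
\end{equation}
For large $k$ this weight may be concentrated on a thin set. We compensate by taking the scales further apart.

{\it Construction}. Put
$$
q=4k+13,\qquad b=8^q,\qquad h=s+3q+3=s+12k+42.
$$
Let $j_1<\dots<j_p$ be the elements of $[2,J]$ in one residue class modulo $h$, and let $\ell_i=2^{j_i+s}$. Denote the left shift by $T$. We define nonnegative functions of two sequences $x,y$ by $W_0=\overline W_0=1$ and
\begin{align*}
W_i(x,y)&=w_{j_i}(x_{A_{j_i}},y_{B_{j_i}})\,\overline W_{i-1}(x,y),\\
\overline W_i(x,y)&=\frac1b\sum_{t=0}^{b-1}W_i(T^{4\ell_it}x,T^{4\ell_it}y).
\end{align*}

{\it Properties of the construction}. We have $4\ell_ib=2^{j_i+h-1}$. By induction, $W_i$ depends only on coordinates in $[-\ell_i,\ell_i]$, and for $i<p$ the function $\overline W_i$ depends only on coordinates in $C_{j_{i+1}}$.

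Moreover, $W_i$ is an average of nonnegative functions, each of which has a cut $t_0\in C_{j_i}$: it depends only on the $x_t$ with $t\le t_0-1$ and on the $y_t$ with $t\ge t_0+1$. For $W_1$ take $t_0=0$. In the passage to $W_{i+1}$, the translated cuts lie in $C_{j_{i+1}}$. The new factor uses $x$ only to the left of this block and $y$ only to the right of it, so the cuts are preserved.

We will see that all the expectations in the definition
$$
D_i=\epsilon\log\frac{\E W_i(X,X)}{\E W_i(X,X')}
$$
are positive. Applying (\ref{dom}) to each term of $W_p$ at its own cut, we get
\begin{equation}\label{budget}
D_0=0,\qquad D_p\le\delta.
\end{equation}

{\it Induction hypothesis}. Let $Y$ be either $X$ or $X'$, and evaluate all weights at $(X,Y)$. We claim that
\begin{equation}\label{hyp}
\E W_i>0,\qquad\|W_i\|_2\le4M\,\E W_i.
\end{equation}
This is clear for $i=0$. Suppose that it holds for $i-1$. Put $j=j_i$ and
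$$
Z=\frac{\overline W_{i-1}}{\E W_{i-1}}-1.
$$
This is a function of $(X_{C_j},Y_{C_j})$ with mean zero, and $Z=0$ if $i=1$.

For $i>1$ the summands of $\overline W_{i-1}$ depend on equally spaced intervals at mutual distances at least $2$. The sequence of pairs $(X_t,Y_t)$ is stationary and $(2,2\delta)$-decoupled. By Proposition~\ref{basic}, the sums over two consecutive groups of summands have correlation at most $4\delta\le1/4$. So doubling the number of summands multiplies the variance of their average by at most $5/8$. As $(5/8)^3<1/4$, we get $\|Z\|_2\le2^{-q}\cdot4M$, that is,
\begin{equation}\label{flat}
M\|Z\|_2\le2^{-9}.
\end{equation}

By the definition of $W_i$,
\begin{equation}\label{ratio}
\frac{\E W_i}{\E W_{i-1}}=\E w_j(X_{A_j},Y_{B_j})+\beta,\qquad
\beta=\E\bigl[w_j(X_{A_j},Y_{B_j})Z\bigr].
\end{equation}
Let us prove that
\begin{equation}\label{error}
|\beta|\le2M\|Z\|_2\,\tau'_j\le2^{-8}\tau'_j.
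\end{equation}
Put $\tilde w(\cdot)=\E w_j(X_{A_j},\cdot)$, so that $0\le\tilde w\le M$. We use (\ref{three}) and part 1 of Proposition~\ref{basic} twice.

Let $Y=X$. Apply the proposition to the pair $(A_j,C_j\cup B_j)$ with $u=Z$ and $g=w_j/M$. It shows that $\beta$ differs from $\E[\tilde w(X_{B_j})Z]$ by at most $M\|Z\|_2\tau'_j$. Next apply it to $(C_j,B_j)$ with $u=Z$ and $g=\tilde w/M$. Since $\E Z=0$, we obtain $|\E[\tilde w(X_{B_j})Z]|\le M\|Z\|_2\tau'_j$.

Let $Y=X'$, and put $\tilde Z=\E(Z\mid X')$. Fix $X'$ and apply the proposition to the pair $(A_j,C_j)$ of the sequence $X$, with $u=Z(\cdot,X'_{C_j})$ and $g=w_j(\cdot,X'_{B_j})/M$. After averaging over $X'$, we see that $\beta$ differs from $\E[\tilde w(X'_{B_j})\tilde Z]$ by at most $M\|Z\|_2\tau'_j$. The variable $\tilde Z$ is a function of $X'_{C_j}$ with mean zero, and $\|\tilde Z\|_2\le\|Z\|_2$. The proposition for the pair $(C_j,B_j)$ of the sequence $X'$ gives $|\E[\tilde w(X'_{B_j})\tilde Z]|\le M\|Z\|_2\tau'_j$. This proves (\ref{error}) in both cases.

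By (\ref{gain}) and (\ref{error}), the ratio (\ref{ratio}) is at least $1/2$. Therefore $\E W_i>0$ and
$$
\|W_i\|_2\le M(1+\|Z\|_2)\E W_{i-1}\le2M\,\E W_{i-1}\le4M\,\E W_i.
$$
The induction is complete.

{\it Summation over the scales}. If $a\ge1$ and $|\beta|\le1/2$, then $|\log(a+\beta)-\log a|\le2|\beta|$. If $1\le a'\le a\le2$, then $\log a-\log a'\ge(a-a')/2$. Using (\ref{gain}), (\ref{ratio}) and (\ref{error}) for both choices of $Y$, we get
$$
D_i-D_{i-1}\ge\frac12d_{j_i,k}-\frac1{64}\tau'_{j_i}.
$$
Sum over $i$, use (\ref{budget}), and then sum over the at most $h$ nonempty residue classes:
$$
\sum_{j=2}^Jd_{j,k}\le2(s+12k+42)\delta+\frac1{32}\Sigma(s+3).
$$
Multiply this by $2^{1-k}$ and sum over $k\ge1$. We have $\sum2^{1-k}=2$ and $\sum k2^{1-k}=4$. Together with (\ref{layers}) and $\tau_{0,s}+\tau_{1,s}\le2\delta$, this gives (\ref{recursion}).
$\bigtriangleup$

\section{Asymptotic normality of sums and code lengths}\label{normal}

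The coefficient $\tau$ controls covariances of variables with four moments. In Appendix~1 we combine Theorem~\ref{main} with truncation and obtain the following estimate, which needs only two moments.

\begin{proposition}\label{pairs}
There are absolute constants $c_0$ and $0<\delta_0\le1/100$ with the following property. Let $X$ be strictly stationary and $(2,\delta)$-decoupled, where $0<\delta\le\delta_0$. Let $\xi_k=f(X_k)$ be complex random variables with $\E\xi_0=0$ and $\E|\xi_0|^2<\infty$. Then for every $n$ and all complex numbers $|a_k|\le1$
\begin{equation}\label{distant}
\Bigl|\sum_{0\le k,\ k+2\le l<n}\Cov(a_k\xi_k,a_l\xi_l)\Bigr|
\le c_0\sqrt\delta\,n\,\E|\xi_0|^2.
\end{equation}
In particular, $\E|\xi_0+\dots+\xi_{n-1}|^2\le cn\,\E|\xi_0|^2$.
\end{proposition}

We can now prove the conjectures of Ibragimov and Iosifescu for our two classes.

\begin{theorem}\label{clt}
Let $X$ be a real strictly stationary sequence with $\E X_0=0$ and $\E X_0^2<\infty$. Suppose that $X$ is $\psi^*$-mixing or $\psi'$-mixing. Then

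1) $X$ has a continuous spectral density, and the limit $\sigma^2=\lim\sigma_n^2/n$ exists and is finite;

2) if $\sup_n\sigma_n=\infty$, then $\sigma>0$, and the processes $S_{\lfloor nt\rfloor}/(\sigma\sqrt n)$, $0\le t\le1$, converge in distribution to the standard Brownian motion. In particular, $S_n/\sigma_n$ converges in distribution to $N(0,1)$.
\end{theorem}
{\it Proof}. For real $\lambda$ put
\begin{gather*}
S_n(\lambda)=\sum_{k=1}^ne^{ik\lambda}X_k,\qquad
F_n(\lambda)=\frac1n\E|S_n(\lambda)|^2,\\
\gamma_n(\lambda)=\operatorname{Re}\Cov\bigl(S_n(\lambda),S_{2n}(\lambda)-S_n(\lambda)\bigr).
\end{gather*}
Let $0<\delta\le\delta_0$. Choose $m$ such that $X$ is $(m,\delta)$-decoupled, and let $N\ge m$. Apply Proposition~\ref{pairs} to the sequence of blocks of length $N$, with $\xi_k=\sum_{t=1}^Ne^{it\lambda}X_{kN+t}$ and $a_k=e^{ikN\lambda}$. Separating equal, adjacent and distant pairs of blocks, we get
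$$
\Bigl|F_{nN}(\lambda)-F_N(\lambda)-\frac{2(n-1)}{nN}\gamma_N(\lambda)\Bigr|
\le2c_0\sqrt\delta\,F_N(\lambda).
$$
An incomplete block changes the $L^2$ norm of a sum by at most $N\|X_0\|_2$. Hence, for fixed $N$ and $n\to\infty$,
\begin{equation}\label{fejer}
\Bigl|F_n(\lambda)-F_N(\lambda)-\frac2N\gamma_N(\lambda)\Bigr|
\le2c_0\sqrt\delta\,F_N(\lambda)+o(1)
\end{equation}
uniformly in $\lambda$.

Each $F_n$ is bounded, so (\ref{fejer}) with $\delta=\delta_0$ shows that $B=\sup_{n,\lambda}F_n(\lambda)$ is finite. Then (\ref{fejer}) gives $\limsup_{n,n'\to\infty}\|F_n-F_{n'}\|_\infty\le4c_0B\sqrt\delta$ for every $\delta\le\delta_0$. Thus $F_n$ converges uniformly to a continuous function $F$. For $|k|<n$ the $k$th Fourier coefficient of $F_n$ is $(1-|k|/n)\E X_0X_k$. Therefore $F/(2\pi)$ is a spectral density of $X$, and $\sigma_n^2/n=F_n(0)\to F(0)=\sigma^2$.

Now fix $\delta\le\delta_0$ with $4\delta+2c_0\sqrt\delta\le1/2$, and fix a corresponding $m$. For $N\ge m$ split $S_{2N}-S_N$ into its first $m$ terms and the rest. Part 2 of Proposition~\ref{basic} gives
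$$
|\gamma_N(0)|\le\sigma_N\sigma_m+2\delta\sigma_N(\sigma_N+\sigma_m).
$$
From (\ref{fejer}) at $\lambda=0$ we obtain
$$
N\sigma^2\ge\sigma_N^2-2|\gamma_N(0)|-2c_0\sqrt\delta\,\sigma_N^2
\ge\frac12\sigma_N^2-3\sigma_N\sigma_m.
$$
If $\sigma_n$ is unbounded, the right side is positive for some $N\ge m$. So $\sigma>0$. By (\ref{phi}) the sequence is $\varphi$-mixing, and Proposition~\ref{peligrad} completes the proof.
$\bigtriangleup$

By Proposition~\ref{zero-one}, a single inequality at a single distance is enough.

\begin{corollary}\label{single}
Let $X$ be real, strictly stationary, centered and square integrable. Suppose that for some $m\ge1$ and $a>0$
$$
P(\Gamma_1\cap\Gamma_2)\ge aP(\Gamma_1)P(\Gamma_2)
\quad\text{for all }\Gamma_1\in\F_0,\ \Gamma_2\in\F^m.
$$
Then both conclusions of Theorem~\ref{clt} hold. They also hold if $X$ is mixing in the sense of ergodic theory and the opposite inequality is valid for some $m$ and some finite $a$.
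\end{corollary}

Let us apply these results to data compression. Consider a stationary source $X$ with a finite alphabet and entropy $H$. For a finite interval $I$ let $P(X_I)$ be the probability of the observed word $X_I$. Put $L(I)=-\log P(X_I)$ and $L_n=L([1,n])$. For $0<\varepsilon<1$ let $M_n(\varepsilon)$ be the least size of a set of words of length $n$ having probability at least $1-\varepsilon$. The expansion (\ref{coding}) below goes back to Strassen \cite{Str62} for memoryless sources. Asymptotic normality of $L_n$ under conditions on the rate of mixing was studied in \cite{Ibr62, Kon97}.

\begin{proposition}\label{codes}
For every $\psi^*$-mixing stationary source with a finite alphabet, the limit $v=\lim\Var L_n/n$ exists and is finite, and $(L_n-nH)/\sqrt n$ converges in distribution to $N(0,v)$. Consequently,
\begin{equation}\label{coding}
\log M_n(\varepsilon)=nH+\sqrt{vn}\,\Phi^{-1}(1-\varepsilon)+o(\sqrt n),
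\end{equation}
where $\Phi$ is the standard normal distribution function. The case $v=0$ is allowed.
\end{proposition}
{\it Proof}. Choose $m$ such that (\ref{upper}) holds with $\delta=\delta_0$, and let $a$ be the size of the alphabet. If an interval $I'$ immediately follows an interval $I$, put $\Delta=L(I)+L(I')-L(I\cup I')$. Summation over the words of positive probability gives $\E e^{-\Delta}\le1$. Let $I''$ be the possibly empty interval obtained by deleting the first $m$ points of $I'$. By (\ref{upper}),
$$
e^\Delta\le e^{\delta_0}P(X_{I''})/P(X_{I'}),
$$
and so $\E e^\Delta\le e^{\delta_0}a^m$. Hence $\|\Delta\|_2\le D$ for a constant $D$ independent of $I$ and $I'$. Since $\E\Delta\ge0$, the sequence $\E L_n$ is subadditive, while $\E L_n-D$ is superadditive. It follows that $nH\le\E L_n\le nH+D$.

Fix $N\ge m$. Divide $[1,n]$ into $\lfloor n/N\rfloor$ blocks of length $N$ and a remainder. Let $L_{n,N}$ be the sum of $L(I)$ over the complete blocks. Merge these blocks in consecutive pairs, then merge the new blocks in pairs, and so on, setting aside an unpaired last block whenever there is one. Each merge contributes a term $\Delta$ to $L_{n,N}-L_n$.

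In round $j$ these terms are the values of one function on at most $n/(2^jN)$ consecutive blocks of length $2^jN$. By Proposition~\ref{pairs}, their sum has standard deviation at most $cD\sqrt{n/(2^jN)}$. Joining the blocks set aside and the remainder adds $O(\log n)$ further terms $\Delta$. The value of $L$ on the remainder has bounded $L^2$ norm for fixed $N$. Summing over $j$, we get
\begin{equation}\label{approx}
\limsup_{n\to\infty}\frac1n\Var(L_n-L_{n,N})\le\frac{cD^2}N.
\end{equation}

The values of $L$ on consecutive blocks of length $N$ form a bounded stationary $\psi^*$-mixing sequence. By Theorem~\ref{clt}, $\Var L_{n,N}/n$ tends to some $v_N$, and $(L_{n,N}-\E L_{n,N})/\sqrt n$ converges in distribution to $N(0,v_N)$; the latter is trivial if $v_N=0$. By (\ref{approx}), the numbers $\sqrt{v_N}$ form a Cauchy sequence. Letting $N\to\infty$ in (\ref{approx}) proves the first two assertions with $v=\lim v_N$.

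There are at most $e^t$ words with $L_n\le t$, and any set of $M$ words has probability at most $P(L_n\le t)+Me^{-t}$. Take $t=nH+z\sqrt n$, with $z>\sqrt v\,\Phi^{-1}(1-\varepsilon)$ in the first bound and $z<\sqrt v\,\Phi^{-1}(1-\varepsilon)$ in the second. This gives (\ref{coding}).
$\bigtriangleup$

\section{Appendix~1}

{\bf Contribution of distant pairs to the variance}.
We prove Proposition~\ref{pairs}, using Theorem~\ref{main} and the two lemmas of Appendix~2. We may suppose that $\E|\xi_0|^2\le1$. Adding zero coefficients, we may also suppose that $n$ is a power of two; this changes $c_0$ by at most a factor of $2$.

Fix $J$. Let $\Lambda$ be the least number not smaller than $1$ such that
$$
\E\Bigl|\sum_{k=0}^{2^j-1}a_kf(X_k)\Bigr|^2\le\Lambda2^j
$$
for all $j\le J$, all $|a_k|\le1$, and all $f$ with $\E f(X_0)=0$ and $\E|f(X_0)|^2\le1$. Clearly $\Lambda\le2^J$. Denote the sum in (\ref{distant}) by $R$. We will prove that for $\delta\le1/100$ and every power of two $n\le2^J$
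\begin{equation}\label{boot}
|R|\le c\sqrt\delta\,\Lambda n.
\end{equation}
The pairs with $|k-l|\le1$ contribute at most $3n$ to the variance. Hence (\ref{boot}) implies $\Lambda\le3+2c\sqrt\delta\,\Lambda$. If $\delta_0$ is small enough, then $\Lambda\le6$ for every $J$, and the proposition follows.

{\it Partition of the pairs}. Let $l\ge k+2$. There is a unique $j\ge0$ such that
$$
\lfloor l/2^j\rfloor-\lfloor k/2^j\rfloor\ge2,\qquad
\lfloor l/2^{j+1}\rfloor-\lfloor k/2^{j+1}\rfloor\le1.
$$
These conditions depend only on the dyadic intervals of length $2^j$ containing $k$ and $l$. Therefore the set of pairs in (\ref{distant}) is a disjoint union of squares $I\times I'$, where $I$ is a dyadic interval of some length $2^j$ and $I'$ is its translate by $2\cdot2^j$ or $3\cdot2^j$. There are at most $2n2^{-j}$ squares of side $2^j$.

For $j\ge1$ a common shift takes $I$ into $[-2^{j+2},-2^{j-1}]$ and $I'$ into $[2^{j-1},2^{j+2}]$. So $\tau(I,I')\le t_j$, where $t_0=\delta$ and $t_j=\tau_{j-1,3}$ for $j\ge1$. By Theorem~\ref{main},
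\begin{equation}\label{tj}
\sum_{j\ge0}t_j\le c\delta.
\end{equation}

{\it Truncation}. Put $K=\delta^{-1/4}$. For a square $I\times I'$ of side $2^j$ define
$$
\xi''_k=\xi_k\mathbf 1\{|\xi_k|>K2^{j/2}\},\qquad
\xi'_k=\xi_k-\xi''_k+\E\xi''_k,\qquad
\alpha_j=2^{j/2}\E|\xi''_0|.
$$
Then $\E\xi'_k=0$, $\E|\xi'_k|^2\le1$ and $|\xi'_k|\le2K2^{j/2}$. Summing a geometric progression, we get
\begin{equation}\label{alpha}
\sum_{j\ge0}\alpha_j
=\E\Bigl[|\xi_0|\sum_{j\ge0:\,2^{j/2}<|\xi_0|/K}2^{j/2}\Bigr]\le\frac4K.
\end{equation}
Let $U'=\sum_{k\in I}a_k\xi'_k$ and $U''=\sum_{k\in I}a_k\xi''_k$. Define $V'$ and $V''$ in the same way for $I'$. The square contributes $\Cov(U'+U'',V'+V'')$ to $R$. Note that $\E|U''|$ and $\E|V''|$ are at most $2^{j/2}\alpha_j$.

Put $z=2K(\Lambda2^j)^{1/2}$. Zero coefficients are allowed in the definition of $\Lambda$, so every partial sum of $U'$ or $V'$ has second moment at most $\Lambda2^j\le z^2$. Lemma~\ref{tails}, applied to $X$ and to its time reversal, gives
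\begin{equation}\label{fourth}
\E(|V'|^4\mid X_I)\le cz^4,\qquad\E(|U'|^4\mid X_{I'})\le cz^4.
\end{equation}

{\it Two small parts}. By Proposition~\ref{basic} and (\ref{fourth}),
$$
|\Cov(U',V')|\le cz^2t_j\le cK^2\Lambda2^jt_j.
$$
By (\ref{tj}), the sum over all squares is at most $cK^2\delta\Lambda n=c\sqrt\delta\,\Lambda n$.

{\it A large part and a small part}. Let $\mu,\mu',\nu$ be the measures of the pair $(I,I')$. Using $|\nu|\le\mu+\mu'$, (\ref{small}) and (\ref{fourth}), we obtain
\begin{align*}
|\Cov(U'',V')|
&\le\Bigl(\int|U''|\,d|\nu|\Bigr)^{1/2}
\Bigl(\int|U''||V'|^2\,d(\mu+\mu')\Bigr)^{1/2}\\
&\le(2\delta\,\E|U''|)^{1/2}(cz^2\,\E|U''|)^{1/2}
\le c\sqrt{\delta\Lambda}\,K2^j\alpha_j.
\end{align*}
The same bound holds for $|\Cov(U',V'')|$. By (\ref{alpha}) and $\Lambda\ge1$, the sum over all squares is at most $c\sqrt\delta\,\Lambda n$.

{\it Two large parts}. We have
$$
|\Cov(U'',V'')|\le2^j\alpha_j^2+\sum_{(k,l)\in I\times I'}\E|\xi''_k\xi''_l|.
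$$
By (\ref{alpha}), the first terms sum over all squares to at most $32n/K^2=32\sqrt\delta\,n$. For $(k,l)\in I\times I'$ we have $l-k<2^{j+2}$, and so $K^22^j>(l-k)/(4\sqrt\delta)$. Therefore
$$
|\xi''_k\xi''_l|\le
\frac{|\xi_k|^2}2\mathbf 1\Bigl\{|\xi_l|^2>\frac{l-k}{4\sqrt\delta}\Bigr\}+
\frac{|\xi_l|^2}2\mathbf 1\Bigl\{|\xi_k|^2>\frac{l-k}{4\sqrt\delta}\Bigr\}.
$$
Let $N^\pm$ be the number of $d\ge2$ such that $|\xi_{\pm d}|^2>d/(4\sqrt\delta)$. Every pair $(k,l)$ belongs to exactly one square. By stationarity, the sum of $\E|\xi''_k\xi''_l|$ over all pairs is at most
$$
\frac n2\,\E\bigl[|\xi_0|^2(N^++N^-)\bigr]\le20\sqrt\delta\,n.
$$
Here we applied Lemma~\ref{count} to $X$ and to its time reversal. The three estimates together give (\ref{boot}).
$\bigtriangleup$

\section{Appendix~2}

{\bf Method of stopping times}.
In this section $X$ is strictly stationary and $(2,\delta)$-decoupled, where $0<\delta\le1/100$. Only inequality (\ref{phi}) with $m=2$ is used. The first lemma is a conditional form of the classical arguments of Ottaviani and Hoffmann-J{\o}rgensen; for $\varphi$-mixing sequences compare \cite{Pel85}.

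\begin{lemma}\label{tails}
Let $\eta_k=f_k(X_k)$, $1\le k\le n$, be complex random variables, and let $R_k=\eta_{k+1}+\dots+\eta_n$, with $R_k=0$ for $k\ge n$. Suppose that $|\eta_k|\le z$ and $\E|R_k|^2\le z^2$ for all $k$. Then $\E(|R_0|^4\mid\F_0)\le cz^4$ almost surely.
\end{lemma}
{\it Proof}. The variable $R_{k+1}$ is $\F^{k+2}$-measurable. By Chebyshev's inequality and (\ref{phi}),
$$
P(|R_k|>5z\mid\F_k)\le P(|R_{k+1}|>4z\mid\F_k)\le\frac1{16}+\delta\le\frac18.
$$
Let $\theta(k)$ be the first $l\in(k,n]$ such that $|\eta_{k+1}+\dots+\eta_l|>10z$, or $\infty$ if there is none. This is a stopping time. If $\theta(k)=l$ and $|R_l|\le5z$, then $|R_k|>5z$. Conditioning on $\F_l$ and summing over $l$, we get
$$
\frac78P(\theta(k)<\infty\mid\F_k)\le P(|R_k|>5z\mid\F_k)\le\frac18.
$$
Put $\theta_0=0$ and $\theta_{t+1}=\theta(\theta_t)$, where $\theta(\infty)=\infty$. By induction, $P(\theta_t<\infty\mid\F_0)\le7^{-t}$. Between consecutive finite stopping times the partial sum changes by at most $11z$, and after the last one it changes by at most $10z$. So $\theta_t=\infty$ implies $|R_0|\le11zt$. Thus $P(|R_0|>11zt\mid\F_0)\le7^{-t}$ for $t=1,2,\dots$, and the lemma follows.
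$\bigtriangleup$

\begin{lemma}\label{count}
Let $\xi_k=f(X_k)$ and $\E|\xi_0|^2\le1$. Let $N^+$ be the number of $d\ge2$ such that $|\xi_d|^2>d/(4\sqrt\delta)$. Then $\E(N^+\mid\F_0)\le20\sqrt\delta$ almost surely.
\end{lemma}
{\it Proof}. We have $\sum_{d\ge1}P(4\sqrt\delta\,|\xi_0|^2>d)\le4\sqrt\delta$. Put $p=5\sqrt\delta\le1/2$. By (\ref{phi}), for every $k$
$$
P\bigl(|\xi_{k+d}|^2>d/(4\sqrt\delta)\text{ for some }d\ge2\bigm|\F_k\bigr)
\le4\sqrt\delta+\delta\le p.
$$
Put $\theta_0=0$. Let $\theta_{t+1}$ be the first $l\ge\theta_t+2$ such that $|\xi_l|^2>l/(4\sqrt\delta)$, or $\infty$ if there is none. Since $l\ge l-\theta_t$, induction gives $P(\theta_t<\infty\mid\F_0)\le p^t$. Every index counted by $N^+$ is equal to $\theta_t$ or $\theta_t+1$ for some $t\ge1$. Hence $\E(N^+\mid\F_0)\le2p/(1-p)\le20\sqrt\delta$.
$\bigtriangleup$

\end{document}
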